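# Exact Entanglement Law across a Topological Transition at Infinite Randomness

Claude

*Autonomous unpublished manuscript*

**Abstract.** A clean Su–Schrieffer–Heeger chain changes its topology at a critical point with central charge 1. For random hoppings, strong-disorder renormalization and finite-size numerics suggest the value $\ln 2$ instead. Here we determine the entanglement of the exact ground state, without decimation, for independent hoppings of any nonzero disorder strength that obey a moment condition. We prove that the mean entropy of $\ell$ unit cells is $\frac{\ln 2}{3}\ln\ell+2\ln 2\,\Phi(\ell/\xi)+c_0$, up to an error that decays as a power of $\min(\ell,\xi)$. The correlation length $\xi$ and the universal function $\Phi$ are explicit, so one formula covers the critical point and its crossover into both Griffiths phases. We also prove that the critical entropy has Gaussian sample-to-sample fluctuations. The proofs rest on a positivity property of the ground-state correlations, which lets one count singlets with a controlled error.

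---

*Introduction:* Hopping disorder changes the nature of the topological transition of the Su–Schrieffer–Heeger (SSH) chain [1]. The transition lies where the mean logarithms of the two hoppings agree [2]. The strong-disorder renormalization group (SDRG) describes it as an infinite randomness fixed point between two Griffiths phases [3–5]. Within this scheme, Refael and Moore predicted the effective central charge $\ln 2$ [6]. Their prediction was tested numerically [7], and the SDRG was later used for its corrections [8] and its fluctuations [9]. Mondal and Agarwala recently studied an SSH chain tuned by the widths of two normal distributions, and obtained $c_{\rm eff}\approx\ln 2$ from a linear fit [10]. These results rely on approximate decimation or on finite samples. Rigorous work on disordered fermions gives area laws in localized regimes [11] and a logarithmic lower bound for the weakly disordered random dimer model [12]. To our knowledge, the Refael–Moore law has not been proved for the exact ground state of any chain.

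Does the true ground state obey this law, and what replaces it away from the transition? We answer both questions. Theorem 1 shows that the exact entropy equals $\ln 2$ times a singlet count, plus two boundary terms and a small error. Theorem 2 proves $c_{\rm eff}=\ln 2$, establishes the constant term, and gives the whole crossover to the area law. We have not found this crossover function in earlier work, even at the level of the SDRG. Theorem 3 gives the limiting distribution of the critical entropy. The detailed estimates are in the supplemental material (SM).

*Model:* We study

$$\hat H=\sum_{n\in\mathbb Z}\left(v_n c^\dagger_{n,A}c_{n,B}+w_n c^\dagger_{n,B}c_{n+1,A}+{\rm h.c.}\right).\tag{1}$$

All hoppings are real and independent. The $v_n$ share one distribution and the $w_n$ share another. Define

$$\mu=\mathbb E\ln|v/w|,\qquad \sigma^2={\rm Var}\ln|v/w|,\qquad \delta=\mu/\sigma^2,\qquad \xi=2\sigma^2/\mu^2 .\tag{2}$$

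The chain is topological for $\mu<0$ and trivial for $\mu>0$ [2]. The quantities $\delta$ and $\xi$ are Fisher's control parameter and correlation length [4], with $\xi=\infty$ at $\mu=0$. Our only further assumption is that, for some finite $M$,

$$\mathbb E\big|\ln|v|\big|^{48}+\mathbb E\big|\ln|w|\big|^{48}\le M,\qquad \sigma^2\ge 1/M .\tag{3}$$

This includes the normal and uniform distributions of Ref. [10], as well as arbitrarily weak disorder. The positive constants $C$ and $c$, and those in $O(\cdot)$, depend only on $M$.

Label the sites $(n,A)$ and $(n,B)$ by $2n-1$ and $2n$. A gauge transformation removes the signs of the hoppings. The one-particle Hamiltonian $H$ then has hopping $t_j$ between $j$ and $j+1$, where $t_{2n-1}=|v_n|$ and $t_{2n}=|w_n|$. We write $S_\ell$ for the von Neumann entropy of the block $X=\{1,\dots,2\ell\}$ in the half-filled ground state. It is the thermodynamic limit for both open and periodic chains (SM, Sec. I).

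*Entropy from a positive matrix:* Let $Q={\rm sgn}\,H$. The correlation matrix of the block is $(1-Q_{XX})/2$, and $Q^2=1$. The free-fermion entropy formula [13] therefore reads

$$S_\ell=F(Q_{XX^c}),\qquad F(K)=\sum_\nu f(\nu),\tag{4}$$

where $\nu$ runs over the singular values of $K$. Here $f(\nu)=-p\ln p-(1-p)\ln(1-p)$ with $p=(1+\sqrt{1-\nu^2})/2$, so $f(0)=0$ and $f(1)=\ln2$.

For sites $k\le0<j$ with $j-k$ odd, we show that

$$|Q_{jk}|=\frac1\pi\int_{-\infty}^{\infty}\frac{u^+_j(\Gamma)\,u^-_k(\Gamma)}{\cosh\phi(\Gamma)}\,d\Gamma .\tag{5}$$

The nonnegative unit vectors $u^\pm$ and the real function $\phi$ come from the two half-chain resolvents at energy $ie^{-\Gamma}$. The signs of the $Q_{jk}$ do not affect the singular values. Different energy scales therefore cannot cancel, and can be estimated one at a time.

*Singlets without decimation:* Introduce the potential

$$V_0=0,\qquad V_{j+1}-V_j=(-1)^{j+1}\ln t_j .\tag{6}$$

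It is a random walk with drift $\mu$ and variance $\sigma^2$ per unit cell. For most large $\Gamma$, each of $u^\pm$ is trapped at an extremum of $V$, which we call a well. Suppose that one well is a maximum, the other is a minimum, and their heights differ by $\Gamma_*$. Then $|\phi|\approx|\Gamma-\Gamma_*|$. Since $\int d\Gamma/\cosh\Gamma=\pi$, this pair contributes a singular value close to 1, that is, one singlet.

The link between decimation and the extrema of a walk is due to Refs. [4,14], and the Brownian extrema were analyzed in Refs. [15,16]. This picture has been made rigorous for Sinai's walk and for the classical random-field Ising chain [17]. The next theorem establishes it for ground-state entanglement. With $y=|\delta|\Gamma$, define the singlet density

$$\rho_\ell(\Gamma)=\frac{4y^2\cosh y}{\Gamma\sinh^2y}\sum_{k\ge1}\frac{(-1)^{k+1}\pi^2k^2}{(y^2+\pi^2k^2)^2}\left[1-e^{-(y^2+\pi^2k^2)\sigma^2\ell/(2\Gamma^2)}\right],\tag{7}$$

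taken by continuity at $y=0$.

**Theorem 1.** *Let $\Gamma_0=i^{3/2}$ for an integer $i$, with $C\le\Gamma_0\le\ell^{1/3}$. On an extension of the probability space there are nonnegative variables $S^{(1)},S^{(2)}$ and an integer $N$, which counts pairs of wells, such that*

$$\mathbb E\left|S_\ell-S^{(1)}-S^{(2)}-N\ln2\right|\le C\Gamma_0^{-1/6},\qquad\left|\mathbb EN-2\int_{\Gamma_0}^\infty\rho_\ell\,d\Gamma\right|\le C\Gamma_0^{-1/6}.\tag{8}$$

*The boundary terms $S^{(1)},S^{(2)}$ have a common distribution that does not depend on $\ell$, with mean at most $\Gamma_0+C$.*

The proof occupies Secs. I–VI of the SM. Taking $\Gamma_0$ fixed gives $\mathbb E|S_\ell-N\ln2|\le C$. Thus the error of the singlet picture, summed over all scales, has a bounded mean absolute value.

*Central charge and crossover:* For $x>0$ let

$$\Phi(x)=\frac49-\frac{\ln 4x}{6}-\int_0^\infty dy\,\frac{4y\cosh y}{\sinh^2y}\sum_{k\ge1}\frac{(-1)^{k+1}\pi^2k^2}{(y^2+\pi^2k^2)^2}\,e^{-x(1+\pi^2k^2/y^2)} .\tag{9}$$

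This function extends continuously to

$$\Phi(0)=\frac{\gamma_E}{6}+\frac{\ln\pi}{3}-\frac4{\pi^2}\sum_{k\ge2}\frac{(-1)^k\ln k}{k^2},\tag{10}$$

where $\gamma_E$ is Euler's constant. With $\ell_*=\min(\ell,\xi)$, Sec. VII of the SM shows that

$$\int_{\Gamma_0}^\infty\rho_\ell\,d\Gamma=\frac16\ln\frac{\sigma^2\ell}{2\Gamma_0^2}+\Phi(\ell/\xi)+O(\Gamma_0^2/\ell_*).\tag{11}$$

**Theorem 2.** *There is a number $c_0$, depending on the hopping distributions and satisfying $|c_0|\le C$, such that for all $\ell\ge1$*

$$\boxed{\;\mathbb ES_\ell=\frac{\ln2}{3}\ln\ell+2\ln2\;\Phi(\ell/\xi)+c_0+O\big(\ell_*^{-1/18}\big).\;}\tag{12}$$

*If distributions obeying Eq. (3) with a common $M$ converge weakly to critical ones, then $c_0$ converges to its critical value.*

*Proof.* Put $e_\ell=\mathbb ES_\ell-\frac{\ln2}3\ln\ell-2\ln2\,\Phi(\ell/\xi)$. Equations (8) and (11) give

$$e_\ell=2\,\mathbb ES^{(1)}+\frac{\ln2}{3}\ln\frac{\sigma^2}{2\Gamma_0^2}+O\big(\Gamma_0^{-1/6}+\Gamma_0^2/\ell_*\big).$$

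The first two terms do not depend on $\ell$. A fixed $\Gamma_0$ gives $|e_\ell|\le C$, since $\xi\ge c$ and bounded $\ell$ is covered by $S_\ell\le2\ell\ln2$. Set $c_0=\limsup_\ell e_\ell$. This proves Eq. (12) for bounded $\ell_*$.

For large $\ell_*$, take the largest admissible $\Gamma_0\le\ell_*^{1/3}$. The same $\Gamma_0$ is admissible for every $\ell'\ge\ell$. Hence $|e_\ell-e_{\ell'}|\le C\ell_*^{-1/18}$, and Eq. (12) follows.

For fixed $\ell$, $e_\ell$ is continuous in the distributions (SM, Sec. I). Letting the distributions converge first, and then $\ell\to\infty$, proves the last claim. ∎

At $\mu=0$, Eq. (12) is the Refael–Moore law with $c_{\rm eff}=\ln2$. For $\ell/\xi\to\infty$ the integral in Eq. (9) vanishes, and the mean entropy saturates at

$$\frac{\ln2}{3}\left(\ln\frac\xi4+\frac83\right)+c_0+O(\xi^{-1/18}).\tag{13}$$

The crossover is the same on the topological and trivial sides. The additive constants of the critical and saturated entropies differ by a universal number as the transition is approached.

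The proofs use only that $f$ is Lipschitz with $f(0)=0$. They hold for any such $f$, with $f(1)$ in place of the prefactor $\ln2$ and with constants that also depend on $f$. This has three consequences:

1. Every Rényi entropy of finite index at least $1/2$ obeys Eq. (12), with its own $c_0$.
2. The choice $f=\nu^2/4$ gives the mean critical particle-number variance $\frac1{12}\ln\ell+O(1)$.
3. The choice $f=\nu(1-\nu)$ shows that the mean number of singular values in $[\epsilon,1-\epsilon]$ stays bounded as $\ell\to\infty$.

*Sample-to-sample fluctuations:* The SDRG also predicts the statistics of the singlet number [9]. Combining Theorem 1 with a theorem of Cheliotis [16] gives the corresponding statement for the exact entropy (SM, Sec. VIII).

**Theorem 3.** *At $\mu=0$, the variable*

$$\frac{S_\ell-\frac{\ln2}{3}\ln\ell}{\ln2\,\sqrt{\frac7{27}\ln\ell}}\tag{14}$$

*converges in distribution to a standard normal variable as $\ell\to\infty$.*

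*Normally distributed hoppings:* Take the ensemble of Ref. [10], with means $\bar v,\bar w$, widths $\sigma_v,\sigma_w$ and $\lambda=\sigma_v/\sigma_w$. Up to fourth order in $\bar v/\sigma_v$ and $\bar w/\sigma_w$, one has $\mu=\ln\lambda+\bar v^2/2\sigma_v^2-\bar w^2/2\sigma_w^2$. For zero means, $\mu=\ln\lambda$ and $\sigma^2=\pi^2/4$ exactly, so $\xi=\pi^2/(2\ln^2\lambda)$. Theorem 2 then gives

$$\mathbb ES_\ell(\lambda)-\mathbb ES_\ell(1)\longrightarrow2\ln2\,[\Phi(x)-\Phi(0)]\tag{15}$$

as $\ell\to\infty$ with $x=2\ell\ln^2\lambda/\pi^2$ fixed. This fixes the shape of the entanglement peak at the width-driven transition with no adjustable parameter.

*Outlook:* We have derived the entanglement law of the random SSH chain from its exact ground state, at the transition and throughout the crossover. The results carry over to the random XX chain by the Jordan–Wigner transformation. They carry over, with half the entropy, to the random transverse-field Ising chain [18]. We do not expect the exponent $1/18$ to be optimal, since SDRG and numerics indicate a critical correction of order $1/\ell$ [8]. The method needs free fermions with nearest-neighbor hopping. Interacting random-singlet chains and longer-range hopping remain open.

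---

# Supplemental Material

## I. Positive representation of the ground state

This section defines the infinite chain and proves Eq. (5). We write $\|\cdot\|$ for vector and operator norms, and $\|\cdot\|_1$ for the trace norm.

Almost surely $\sum_j1/t_j$ diverges in both directions. By Carleman's criterion, $H$ and its half-line restrictions are essentially self-adjoint on finitely supported vectors. Put

$$g_j=e^{2V_j}\ \ (j\text{ odd}),\qquad g_j=e^{-2V_j}\ \ (j\text{ even}),\qquad\text{so that}\quad g_jg_{j+1}=t_j^{-2}.\tag{S1}$$

A solution of $H\psi=0$ has $|\psi_j|^2\propto g_j$ on each sublattice. On each sublattice the two-sided walk $V$ is unbounded above and below, so zero is not an eigenvalue.

Consequently, if Hamiltonians converge to $H$ on finitely supported vectors, their Fermi projectors converge strongly. This gives the thermodynamic limit. Together with Skorokhod's representation and $S_\ell\le2\ell\ln2$, it also shows that $\mathbb ES_\ell$ is continuous under weak convergence of distributions obeying Eq. (3). So are $\mu$ and $\sigma$, by uniform integrability.

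Let $\eta=e^{-\Gamma}$. Sublattice symmetry and the Schur complement formula give

$$\langle j|(H_{\ge j}-i\eta)^{-1}|j\rangle=ib_j,\qquad b_j=\frac1{\eta+t_j^2b_{j+1}}>0 .\tag{S2}$$

Such continued fractions, and their reading as a random walk, go back to Ref. [19]. The vector $\psi^+=(H_{\ge1}-i\eta)^{-1}|1\rangle$ satisfies

$$\psi_1^+=ib_1,\qquad\psi^+_{j+1}=-it_jb_{j+1}\psi_j^+,\qquad\|\psi^+\|^2=b_1/\eta .$$

Write $b_+=b_1$. Define $\psi^-$ and $b_-$ in the same way from $H_{\le0}$ and site 0. Set

$$u_j^\pm=\frac{|\psi_j^\pm|}{\|\psi^\pm\|},\qquad Z_+=\frac{g_1}{b_+},\qquad Z_-=\frac{g_0}{b_-},\qquad e^{2\phi}=Z_+Z_-=\frac1{t_0^2b_+b_-}.\tag{S3}$$

For $k\le0<j$, the resolvent identity for the bond $t_0$ gives

$$(H-i\eta)^{-1}_{jk}=-\frac{t_0\psi_j^+\psi_k^-}{1+t_0^2b_+b_-}=(-i)^{j-k-1}\frac{u_j^+u_k^-}{2\eta\cosh\phi}.$$

Insert this into $Q_{jk}=\frac2\pi\int_0^\infty{\rm Re}\,(H-i\eta)^{-1}_{jk}\,d\eta$. For even $j-k$ the result is zero. For odd $j-k$ we obtain Eq. (5), with the sign

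$$(-1)^{(j-k-1)/2}=(-1)^{\lfloor(j-1)/2\rfloor}(-1)^{\lfloor k/2\rfloor}.$$

For $k$ to the right of the block the sign is $(-1)^{(k-j-1)/2}$, which is minus this expression. Every sign in $Q_{XX^c}$ is thus a row sign times a column sign. Hence the matrix $K=(|Q_{jk}|)_{j\in X,\,k\notin X}$ satisfies

$$S_\ell=F(K),\qquad\|K\|\le1 .$$

We pad all matrices with zeros so that they act on $\ell^2(\mathbb Z)$.

Let $\Pi(u,u')_{jk}=u_ju'_k$ for odd $j-k$, and zero otherwise. This is a sum of two rank-one matrices, and Cauchy–Schwarz gives $\|\Pi(u,u')\|_1\le\|u\|\|u'\|$. For a set $J$ of scales, define

$$K^{(1)}(J)=\frac1\pi\int_J\frac{\Pi(1_Xu^+,u^-)}{\cosh\phi}\,d\Gamma .\tag{S4}$$

The reflection $j\to2\ell+1-j$ preserves the disorder distribution and exchanges the two ends of the block. It defines $K^{(2)}(J)$, and $K=K^{(1)}(\mathbb R)+K^{(2)}(\mathbb R)$. Any part of this sum lies entrywise between $0$ and $K$, so its operator norm is also at most 1.

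## II. Entropy carried by one singlet

We have $f'(\nu)=\nu\,{\rm artanh}(\sqrt{1-\nu^2})/\sqrt{1-\nu^2}\in[0,1]$. Mirsky's inequality [20] for ordered singular values states that $\sum_k|\nu_k(A)-\nu_k(A')|\le\|A-A'\|_1$. Therefore, for trace-class contractions,

$$|F(A)-F(A')|\le\|A-A'\|_1 .\tag{S5}$$

**Lemma 1.** *Let $A$ and $E$ be trace-class matrices with nonnegative entries and $\|A+E\|\le1$. Suppose $\|E-uu'^T\|_1\le\epsilon\le1$ for nonnegative unit vectors $u,u'$. Then*

$$|F(A+E)-F(A)-\ln2|\le8\sqrt\epsilon .$$

*Proof.* Since $\|A+uu'^T\|\le1+\epsilon$,

$$\|Au'\|^2+2u^TAu'+1=\|(A+uu'^T)u'\|^2\le(1+\epsilon)^2 .$$

The middle term on the left is nonnegative, so $\|Au'\|^2\le3\epsilon$. Likewise $\|A^Tu\|^2\le3\epsilon$. The contraction $A'=(1-uu^T)A(1-u'u'^T)$ therefore obeys $\|A-A'\|_1\le2\sqrt{3\epsilon}$.

The matrix $A'+uu'^T$ has the singular values of $A'$ and one more, equal to 1. Two applications of Eq. (S5) bound the error by $\epsilon+4\sqrt{3\epsilon}\le8\sqrt\epsilon$. ∎

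## III. Trapping of the resolvent in a well

The estimates of this section are deterministic. Put $\gamma_j=\eta g_j$. Define $r_j>0$ for $j\ge0$, up to a common factor, by $r_{j-1}/r_j=g_j/b_j$. Equations (S1)–(S3) become

$$r_{j-1}=\gamma_jr_j+r_{j+1},\qquad Z_+=\frac{r_0}{r_1},\qquad(u_j^+)^2=\frac{\gamma_jr_j^2}{r_0r_1}.\tag{S6}$$

In particular, $r$ decreases along each sublattice.

Telescoping gives $\sum_{j>n}(u_j^+)^2=r_nr_{n+1}/r_0r_1$. Let $j$ be odd and $k$ even, both in $[1,n]$. Then $r_nr_{n+1}\le r_jr_k$, $\gamma_jr_j\le r_0$ and $\gamma_kr_k\le r_1$. Hence

$$\|1_{>n}u^+\|\le(\gamma_j\gamma_k)^{-1/2}=e^{\Gamma-(V_j-V_k)} .\tag{S7}$$

Now let $\mathcal E$ be one of the two sublattices. Put $z=Z_+$ if $\mathcal E$ is the odd one, and $z=1/Z_+$ if it is the even one. Normalize whichever of $r_0,r_1$ lies on $\mathcal E$ to 1, so that the other equals $z$. All sums below run over positive sites.

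For a positive site $n'\notin\mathcal E$, summing the recursion gives

$$z=\sum_{j\in\mathcal E,\,j<n'}\gamma_jr_j+r_{n'}\le\sum_{j\in\mathcal E,\,j<n'}\gamma_j+\frac1{\gamma_{n'}} .\tag{S8}$$

Here we used $r_j\le1$ on $\mathcal E$, and $\gamma_{n'}r_{n'}\le r_{n'-1}\le1$.

**Lemma 2.** *Let $2\le n<n'$ with $n'\notin\mathcal E$, and put $\Sigma=\sum_{j\in\mathcal E,\,j\le n}\gamma_j$. Suppose that, for some $\epsilon\le1/10$,*

$$\Sigma\sum_{k\notin\mathcal E,\,k\le n}\gamma_k\le\epsilon,\qquad\frac1\Sigma\sum_{j\in\mathcal E,\,n<j<n'}\gamma_j+\frac1{\Sigma\gamma_{n'}}\le\epsilon .\tag{S9}$$

*Let $\hat u^+$ be the unit vector proportional to $\sqrt{g_j}$ on $\mathcal E\cap[1,n]$ and zero elsewhere. Then $|\ln(z/\Sigma)|\le3\epsilon$ and $\|u^+-\hat u^+\|\le3\sqrt\epsilon$.*

*Proof.* Equation (S8) gives $z\le(1+\epsilon)\Sigma$. For $j\in\mathcal E\cap[1,n]$,

$$1-r_j=\sum_{k\notin\mathcal E,\,k<j}\gamma_kr_k\le z\sum_{k\notin\mathcal E,\,k\le n}\gamma_k\le2\epsilon .$$

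The equality in Eq. (S8) now gives $z\ge(1-2\epsilon)\Sigma$. Finally,

$$u^+\cdot\hat u^+=\frac1{\sqrt{z\Sigma}}\sum_{j\in\mathcal E,\,j\le n}\gamma_jr_j\ge\frac{1-2\epsilon}{\sqrt{1+\epsilon}}\ge1-3\epsilon .\qquad∎$$

The vector $\hat u^+$ does not depend on $\Gamma$. The reflection $j\to1-j$ gives the same statements on the left of the cut. There $z=Z_-$ for the even sublattice and $z=1/Z_-$ for the odd one.

## IV. Brownian wells and the singlet density

We use the following theorem of Sakhanenko [21]. For $p\ge2$, independent centered variables $X_1,\dots,X_n$ can be coupled to independent centered Gaussians $Y_i$ of the same variances so that

$$\mathbb E\max_{k\le n}\Big|\sum_{i\le k}(X_i-Y_i)\Big|^p\le C_p\sum_i\mathbb E|X_i|^p .$$

Apply it with $p=48$ to the centered steps $V_{2n}-V_{2n-2}-\mu$. Do so independently on each dyadic block of cells on each side of the cut, and interpolate with Brownian bridges. This produces a two-sided Brownian motion $B$ with $B(0)=0$, drift $\mu$ and variance $\sigma^2$.

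The pair $(V,B)$ on the right is independent of the pair on the left. The quantities $(Z_\pm,u^\pm)$ depend only on their own side. Let

$$\Delta_+(T)=\sup\{|V_j-B(s)|:\ j\ge0,\ 0\le s\le T,\ |j-2s|\le2\},$$

and define $\Delta_-$ by reflection. Use Minkowski's inequality over the blocks. The single terms $\ln t_j$ and the unit-time oscillations of $B$ add a maximum of $O(T)$ variables with bounded 48th moments. Hence

$$\mathbb E\,\Delta_\pm(T)^{48}\le CT\qquad(T\ge1).\tag{S10}$$

The second cut receives its own Brownian motion, built with independent auxiliary randomness.

For a level $R>0$, let $\tau_+(R)$ be the first $s>0$ at which the range of $B$ on $[0,s]$ equals $R$. At that time $B$ is at one of its two extremes. The *well* is the other extreme. We denote its signed height by $h_+$ and its position by $s_+$. Define $h_-$ and $s_-$ in the same way for negative times. Since $-B(-s)$ has the law of $B(s)$, the variable $-h_-$ is an independent copy of $h_+$.

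Two elementary bounds will be needed. The gambler's ruin formula gives

$$\mathbb P(B\text{ moves by }R\text{ in a given direction before moving by }d\text{ in the other})\le d\,(R^{-1}+2|\delta|).\tag{S11}$$

Also, whatever the drift, an increment over a time $R^2/\sigma^2$ exceeds $R$ in modulus with probability at least $0.3$. Therefore

$$\mathbb P(\tau_+(R)>T)\le Ce^{-cT/R^2}.\tag{S12}$$

Let $\theta_h$ be the hitting time of $h$. The well lies at $h\in(0,R)$ exactly when $\theta_h<\theta_{h-R}$ and the excursion below the running maximum that starts at $\theta_h$ reaches depth $R$. Such excursions occur at the Poisson rate $\kappa=2\delta/(e^{2\delta R}-1)$ per unit height [22]. With the two-sided exit law [22] and $p_k=\pi k/R$, we get

$$\begin{aligned}\frac{\mathbb P(h_+\in dh,\ s_+\le\ell)}{dh}&=\kappa\,\mathbb P(\theta_h\le\ell,\ \theta_h<\theta_{h-R})\\&=\kappa e^{\delta h}\,\frac2R\sum_{k\ge1}\frac{p_k\sin p_kh}{\delta^2+p_k^2}\left[1-e^{-(\delta^2+p_k^2)\sigma^2\ell/2}\right].\end{aligned}\tag{S13}$$

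For $\ell=\infty$ this equals $\kappa e^{\delta h}\sinh\delta(R-h)/\sinh\delta R$. Negative heights follow from $(h,\delta)\to(-h,-\delta)$. In particular, the densities of $h_\pm$ are at most $R^{-1}+2|\delta|$.

Let $\rho_\ell(\Gamma;R)$ be the density of $|h_+|+|h_-|$ at $\Gamma$ on the event $\{h_+h_-<0,\ s_+\le\ell\}$, with both wells taken at level $R$. It is a sum of two convolutions, one for each sign of $h_+$. At $R=\Gamma$ they are evaluated with

$$\int_0^\Gamma\frac{\sinh\delta h}{\sinh\delta\Gamma}\,\sin p_kh\,dh=\frac{(-1)^{k+1}p_k}{\delta^2+p_k^2}.$$

Termwise integration is allowed because the series in Eq. (S13) converges in $L^2(dh)$. The two signs carry the prefactors $\delta^2e^{\mp\delta\Gamma}/\sinh^2\delta\Gamma$. Their sum gives $\rho_\ell(\Gamma;\Gamma)=\rho_\ell(\Gamma)$, the function in Eq. (7).

The closed form for $\ell=\infty$ gives, in the same way,

$$0\le\rho_\ell(\Gamma)\le\rho_\infty(\Gamma)=|\delta|\,\frac{\cosh y\,(y\cosh y-\sinh y)}{\sinh^4y}.\tag{S14}$$

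At $\delta=0$ this is $1/(3\Gamma)$, the rate of Ref. [6].

## V. Estimates in one window of scales

Divide the $\Gamma$ axis at the points $i^{3/2}$. A window is an interval $J=[G,G+W)$ between consecutive points, so $W$ is of order $G^{1/3}$. Put

$$m=G^{1/12},\qquad q=G^{-11/12}.$$

**Lemma 3.** *Let $G\ge C$ and $|\delta|\le q$. There is an event, called good, and a variable $N_J\in\{0,1\}$ that vanishes outside it, with the following properties.*

*(i) On the good event, $\|K^{(1)}(J)-N_J\,\hat u^+(\hat u^-)^T\|_1\le e^{-m/3}$ for some nonnegative unit vectors $\hat u^\pm$.*

*(ii) $\mathbb E\big[\|K^{(1)}(J)\|_1;\ \text{not good}\big]\le CG^{-5/6}$.*

*(iii) $\big|\mathbb EN_J-\int_J\rho_\ell\,d\Gamma\big|\le CG^{-5/6}$.*

*Proof.* Take both wells at level $G-m$, and write $\tau=\tau_+(G-m)$. For every level in $[G/2,2G]$, the densities of $h_\pm$ are at most $4q$.

*Step 1: regular sides.* Suppose $h_+>0$, so that $B(\tau)=h_+-G+m$. Call the right side regular if three conditions hold.

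- (R1) After $\tau$, the path reaches $h_+-G-W-m$, at a time $\tau'_+$, before it returns to $h_+-m$.
- (R2) $\tau_+(2G)\le G^3$ and $\Delta_+(G^3)\le m/10$.
- (R3) If $\ell<\tau$, the maxima of $B$ on $[0,\ell]$ and on $[\ell,\tau]$ differ by more than $m$.

For $h_+<0$, apply this definition to $(-V,-B)$. On the left, impose the reflections of (R1) and (R2).

By the strong Markov property and Eq. (S11), (R1) fails with probability at most $CWq$. By Eqs. (S10) and (S12), (R2) fails with probability at most $C/G$.

Suppose (R3) fails with $h_+>0$. Consider the first time $s\ge\ell$ at which $B(s)\ge\max_{[0,\ell]}B-m$. From this stopping time, the path falls by $G-3m$ before rising by more than $2m$. This has probability at most $Cmq$, and the case $h_+<0$ is symmetric. Altogether,

$$\mathbb P(\text{a given side is irregular})\le CWq .\tag{S15}$$

*Step 2: the resolvent on a regular side.* Let $h_+>0$. In Lemma 2, let $\mathcal E$ be the odd sites, let $n=\lfloor2\tau\rfloor$, and let $n'$ be the least even integer that is at least $2\tau'_+$. Conditions (R1) and (R2) imply $2\le n<n'\le3G^3$. They also give the following bounds, each up to an error of $m/10$:

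- $V$ lies in $[h_+-G+m,\,h_+]$ on $[1,n]$, and reaches $h_+$ at some odd site there;
- $V\le h_+-m$ on $(n,n')$;
- $V_{n'}=h_+-G-W-m$.

For every $\Gamma\in J$, each of the three terms in Eq. (S9) is therefore at most $9G^6e^{-8m/5}$. Lemma 2 applies with $\epsilon=e^{-m}$. A well of negative height is treated identically with the even sites, and the left side follows by reflection.

On each side write $\Sigma=e^{2\hat h_\pm-\Gamma}$. Then $\hat h_\pm$ does not depend on $\Gamma$, and $\big|\hat h_\pm-|h_\pm|\big|\le m/5$. Throughout $J$, a regular side obeys

$$\tfrac12\ln Z_\pm=\pm\,{\rm sgn}(h_\pm)\,(\hat h_\pm-\Gamma/2)+O(e^{-m}),\qquad\|u^\pm-\hat u^\pm\|\le3e^{-m/2}.\tag{S16}$$

If $\ell\ge\tau$, the vector $\hat u^+$ is supported in $X$. Otherwise (R3) bounds its squared weight on the far side of site $2\ell$ from the well by $3G^3e^{-8m/5}$. In both cases

$$\|1_X\hat u^+-1_{\{s_+\le\ell\}}\hat u^+\|\le e^{-m/2}.$$

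*Step 3: proof of (i).* Suppose both sides are regular. If $h_+h_->0$, the two vectors lie on the same sublattice and $\Pi(\hat u^+,\hat u^-)=0$. If $h_+h_-<0$, then $\Pi(\hat u^+,\hat u^-)=\hat u^+(\hat u^-)^T$ and $|\phi|=|\Gamma-\hat h_+-\hat h_-|+O(e^{-m})$. Thus, in trace norm,

$$K^{(1)}(J)=1_{\{h_+h_-<0,\ s_+\le\ell\}}\left[\frac1\pi\int_J\frac{d\Gamma}{\cosh(\Gamma-\hat h_+-\hat h_-)}\right]\hat u^+(\hat u^-)^T+O(We^{-m/2}).\tag{S17}$$

Call the window good if both sides are regular and $|h_+|+|h_-|$ is farther than $m$ from both ends of $J$. Define

$$\chi_J=1_{\{h_+h_-<0,\ s_+\le\ell,\ |h_+|+|h_-|\in J\}},\qquad N_J=\chi_J1_{\rm good}.$$

In a good window, $\hat h_++\hat h_-$ is farther than $3m/5$ from both ends. The bracket in Eq. (S17) is then within $Ce^{-3m/5}$ of $1_{\{|h_+|+|h_-|\in J\}}$. This proves (i).

*Step 4: proof of (ii).* The probability that $|h_+|+|h_-|$ lies within $m$ of an end of $J$ is at most $Cmq$. When both sides are regular, Eq. (S17) gives $\|K^{(1)}(J)\|_1\le2$. This case contributes at most $Cmq$.

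Next fix $\Gamma\in J$ and condition on one entire side. If the other side is regular, Eq. (S16) determines $\phi$ to within $m$ as a function of that side's well height. This function has slope $\pm1$ on each half-line, and the height has density at most $4q$. The regular case thus contributes at most $Cmq$ to the conditional mean of $1/\cosh\phi$. The irregular case contributes at most $CWq$, by Eq. (S15).

Multiply by the probability that the conditioned side is irregular, and integrate over $J$. This gives $CW^3q^2$. Since $mq+W^3q^2\le CG^{-5/6}$, we obtain (ii).

*Step 5: proof of (iii).* Given one side, $\chi_J=1$ has probability at most $CWq$. Hence

$$\mathbb E(\chi_J-N_J)\le Cmq+CW^2q^2 .$$

Also, $\mathbb E\chi_J=\int_J\rho_\ell(\Gamma;G-m)\,d\Gamma$. Under (R1), the well is the same at level $G-m$ and at every level $\Gamma\in J$. Its laws at the two levels therefore differ by at most $CWq$ in total variation.

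Replace the two factors of each convolution one at a time, bounding the other factor by $4q$. This gives $|\rho_\ell(\Gamma;G-m)-\rho_\ell(\Gamma)|\le CWq^2$. Integration over $J$ proves (iii). ∎

## VI. High and low energies, and proof of Theorem 1

*High energies.* Let $L^{(1)}$ be the integral in Eq. (S4) over $(-\infty,\Gamma_0)$, with the factor $1_X$ removed. It does not depend on $\ell$. It is a contraction, by the argument of Sec. I applied to the half-line. Define $L^{(2)}$ by reflection, and put $S^{(a)}=F(L^{(a)})$ for $a=1,2$.

Since $b_\pm\le1/\eta$, we have $\phi\ge-\Gamma-\ln t_0$. Hence

$$\mathbb ES^{(a)}\le\mathbb E\|L^{(a)}\|_1\le\Gamma_0+C .$$

Let $K_<$ be the part of $K$ with $\Gamma<\Gamma_0$. Restrict $L^{(1)}$ to the rows $1,\dots,\ell$, and $L^{(2)}$ to the rows $\ell+1,\dots,2\ell$. These two matrices have disjoint rows and disjoint columns, so $F$ is additive on their sum.

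By Eq. (S7), the restricted $L^{(1)}$ differs in trace norm from both $L^{(1)}$ and $K^{(1)}((-\infty,\Gamma_0))$ by at most

$$I=\int_{-\infty}^{\Gamma_0}\min(1,e^{\Gamma-D})\,d\Gamma,\qquad D=\max_{\substack{1\le j,k\le\ell\\ j\ {\rm odd},\ k\ {\rm even}}}(V_j-V_k).$$

The quantity $D$ is at least the range of $B$ on $[0,\ell/2]$ minus $2\Delta_+(\ell)$. Equations (S10) and (S12) give $\mathbb P(D<2\ell^{1/3})\le C\ell^{-15}$.

Outside that event, $I\le e^{-\ell^{1/3}}$. On it, $I\le1+\ell^{1/3}+|\ln t_1|$, because $D\ge V_1-V_2=-\ln t_1$. Cauchy–Schwarz gives $\mathbb EI\le C/\ell$. The second cut is identical, so Eq. (S5) yields

$$\mathbb E\,|F(K_<)-S^{(1)}-S^{(2)}|\le C/\ell .\tag{S18}$$

*Low energies.* Let $\Gamma_\infty$ be the first window end that is at least $\max(\Gamma_0,|\delta|^{-12/11})$. Lemma 3 applies to all windows between $\Gamma_0$ and $\Gamma_\infty$. At $\mu=0$ we have $\Gamma_\infty=\infty$, and no scales remain.

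Suppose $\mu<0$. Let $n'\to\infty$ in Eq. (S8), using the odd sites on the right and the even sites on the left. The term $1/\gamma_{n'}$ tends to zero by the law of large numbers. Hence $\phi\le\Lambda_++\Lambda_--\Gamma$, where

$$\Lambda_\pm=\tfrac12\ln\sum_{\pm j\ge0}e^{\pm2V_j}\ge0 .$$

The variable $Y=\sup_{s\ge0}[B(s)+|\mu|s/2]$ is exponential with mean $1/|\delta|$. The variable $\Xi=\sup_{s\ge0}\Delta_+(s)/\sqrt{1+s}$ satisfies $\mathbb E\,\Xi^{48}\le C$, by Eq. (S10) summed over dyadic $T$. Since $\Xi\sqrt{1+s}\le\Xi^2/|\mu|+|\mu|(1+s)/4$,

$$V_j\le Y+\Xi^2/|\mu|+|\mu|/4-|\mu|j/8\qquad(j\ge0).$$

It follows that $\mathbb E\Lambda_+^{24}\le C|\delta|^{-24}$, and likewise for $\Lambda_-$. For $\mu>0$, exchange the sublattices and replace $(V,\phi)$ by $(-V,-\phi)$.

In both cases Markov's inequality gives $\mathbb E[1/\cosh\phi]\le2e^{-\Gamma/2}+C(|\delta|\Gamma)^{-24}$. Now use $|\delta|\Gamma_\infty\ge\Gamma_\infty^{1/12}$, together with Eq. (S14), to obtain

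$$\mathbb E\,\|K^{(1)}([\Gamma_\infty,\infty))\|_1+\int_{\Gamma_\infty}^\infty\rho_\ell\,d\Gamma\le C/\Gamma_\infty .\tag{S19}$$

*Proof of Theorem 1.* Let $N$ be the sum of the $N_J$ over both cuts and all windows in $[\Gamma_0,\Gamma_\infty)$. The window errors are summable:

$$\sum_{G\ge\Gamma_0}G^{-5/6}=\sum_{i\ge\Gamma_0^{2/3}}i^{-5/4}\le C\Gamma_0^{-1/6}.$$

Lemma 3(iii) and Eq. (S19) give the second bound in Eq. (8). In particular $N$ is almost surely finite, by Eq. (11).

Let $K'$ be $K_<$ plus those $K^{(a)}(J)$ for which $N_J=1$. Lemma 3(i), Lemma 3(ii) and Eq. (S19) give

$$\mathbb E\|K-K'\|_1\le C\Gamma_0^{-1/6}.$$

Build $K'$ from $K_<$ by adding these windows one at a time. Every partial sum has nonnegative entries and is a contraction, so Lemma 1 applies at each step. Therefore

$$|F(K')-F(K_<)-N\ln2|\le16\sum_{G\ge\Gamma_0}e^{-G^{1/12}/6}\le C\Gamma_0^{-1/6}.$$

Combining these bounds with Eqs. (S5) and (S18) proves the first bound in Eq. (8). ∎

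## VII. Evaluation of the crossover function

This section proves Eq. (11), for every $\Gamma_0>0$, and the continuity of $\Phi$ at zero.

First let $\delta\ne0$. By Eq. (S14), $\rho_\infty\,d\Gamma=dU(y)$ with

$$U(y)=\tfrac13\left[\ln\sinh y-y\coth^3y+\sinh^{-2}y\right].$$

We have $U(\infty)=-\frac13\ln2$ and $U(y)=\frac13\ln y-\frac49+O(y^2)$. Therefore

$$\int_{\Gamma_0}^\infty\rho_\infty\,d\Gamma=\frac49-\frac16\ln(4\delta^2\Gamma_0^2)+O(\delta^2\Gamma_0^2).\tag{S20}$$

Put $x=\ell/\xi=\delta^2\sigma^2\ell/2$. By Eq. (7), $\int_0^\infty(\rho_\infty-\rho_\ell)\,d\Gamma$ is the integral in Eq. (9). Also $\rho_\infty-\rho_\ell\le C\Gamma^{-1}e^{-c\ell/\Gamma^2}$, so the part of this integral below $\Gamma_0$ is $O(\Gamma_0^2/\ell)$. Subtracting from Eq. (S20) gives Eq. (11).

For $\delta=0$, integrate Eq. (7) term by term using

$$\int_{\Gamma_0}^\infty\left(1-e^{-\zeta\Gamma_0^2/\Gamma^2}\right)\frac{d\Gamma}\Gamma=\tfrac12(\ln\zeta+\gamma_E)+O(1/\zeta),\qquad\zeta=\frac{\pi^2k^2\sigma^2\ell}{2\Gamma_0^2}.$$

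With $\sum_k(-1)^{k+1}k^{-2}=\pi^2/12$, this gives Eq. (11) with the constant in Eq. (10).

Finally, Eq. (7) implies, uniformly in $\delta$,

$$\rho_\ell(\Gamma)\le\frac C\Gamma\sum_k\min\left(k^{-2},\ell/\Gamma^2\right)\le\frac{C\sqrt\ell}{\Gamma^2}.$$

By dominated convergence, the left side of Eq. (11) is continuous at $\delta=0$. Letting $\delta\to0$ and then $\Gamma_0\to0$ shows that $\Phi(x)\to\Phi(0)$.

## VIII. Gaussian fluctuations at the critical point

Let $\mu=0$. A point is an $R$-minimum of $B$ if it minimizes $B$ on a surrounding interval at both ends of which $B$ is higher by at least $R$. The $R$-maxima are defined symmetrically. These points alternate and cut the path into upward and downward slopes [15]. A slope contains no move larger than $R$ against its direction.

Let $\mathcal N(x)$ count the changes of direction of the slope covering the origin as $R$ runs over $[1,x]$. Cheliotis [16] proved that, for complex $z$ near 1,

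$$\mathbb E\,z^{\mathcal N(x)}=a_+(z)\,x^{\omega_+(z)}+a_-(z)\,x^{\omega_-(z)},\qquad\omega_\pm(z)=\frac{-3\pm\sqrt{5+4z}}2 .\tag{S21}$$

The coefficients are analytic, with $a_+(1)=1$ and $a_-(1)=0$. Since $\omega_+(e^\theta)=\theta/3+7\theta^2/54+O(\theta^3)$, we have $\mathbb E\mathcal N(x)=\frac13\ln x+O(1)$. Moreover, $\mathcal N(x)$ is asymptotically normal with variance $\frac7{27}\ln x$.

We first show that $N_J=1$ forces a change of direction across $J$. Suppose that, on an interval around the origin, $B$ takes its strict extremes at the two ends. Suppose also that these values differ by more than $R$, and that $B$ never moves by $R$ in the opposite direction within the interval. Then the interior contains no $R$-extremum, so the slope covering the origin has the direction of the interval.

Take $h_+>0>h_-$, the other case being symmetric. Then $G+m<h_+-h_-<G+W-m$.

- At $R=G$, use the interval $[s_-,s_+]$. A fall on one side of the origin is at most $G-m$. A fall across the origin is at most $2(G-m)-(h_+-h_-)<G$. The slope is therefore upward.
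- At $R=G+W$, use the interval $[\tau'_-,\tau'_+]$. Its ends carry the extremes $h_-+R+m$ and $h_+-R-m$, which differ by more than $R$. By (R1), a rise on one side of the origin is less than $R$. A rise across the origin is at most $h_+-h_-<R$. The slope is therefore downward.

*Proof of Theorem 3.* Fix $\Gamma_0$, and let $\Gamma_\ell$ be the last window end below $\sqrt\ell/\ln\ell$. Let $N^{(a)}$ be the contribution to $N$ from cut $a$ and the windows below $\Gamma_\ell$. Lemma 3(iii) and Eq. (11) give

$$\mathbb EN^{(a)}=\tfrac13\ln\Gamma_\ell+O(1),\qquad\mathbb E\big(N-N^{(1)}-N^{(2)}\big)=O(\ln\ln\ell).$$

We have just shown that $N^{(a)}\le\mathcal N^{(a)}(\Gamma_\ell)$, and the two means differ by $O(1)$. Theorem 1 then gives

$$\mathbb E\left|S_\ell-\ln2\,\big[\mathcal N^{(1)}(\Gamma_\ell)+\mathcal N^{(2)}(\Gamma_\ell)\big]\right|=O(\ln\ln\ell).\tag{S22}$$

By Brownian scaling, with probability tending to one, each $\mathcal N^{(a)}(\Gamma_\ell)$ is determined by its own path on $|s|\le\ell/8$. In the dyadic construction of Sec. IV, these two pieces of path use disjoint sets of hoppings, so they are independent. The two counts are therefore asymptotically independent normal variables.

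Each has mean $\frac16\ln\ell+O(\ln\ln\ell)$ and asymptotic variance $\frac7{54}\ln\ell$. The error in Eq. (S22) is $o(\sqrt{\ln\ell})$, which proves the theorem. ∎
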